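# Landau–Ginzburg mirror symmetry for all admissible groups and all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be an invertible polynomial and $G$ any admissible group of diagonal symmetries. We prove that Saito's Frobenius manifold of $W^T$ has exactly one homogeneous extension to a $G^T$-equivariant cohomological field theory on the standard orbifold state space, and that the quotient of this theory by $G^T$ is the FJRW theory of $(W,G)$. This holds in every genus and for all insertions, including broad ones. We also prove Krawitz's conjecture that the FJRW ring of $(W,G)$ is the orbifold Jacobian ring of $(W^T,G^T)$. The main tool is a reconstruction theorem that does not require semisimplicity.

## 1. Introduction

Let $W$ be an invertible polynomial: a sum of Fermat, chain and loop polynomials in disjoint variables, with all exponents $a_i\ge2$. Let $\Gamma$ be its group of diagonal symmetries. A subgroup $G\subset\Gamma$ is *admissible* if it contains the exponential grading element $J$. Fan, Jarvis and Ruan [FJR1, FJR2] attach a cohomological field theory (CohFT) to $(W,G)$. The mirror pair is $(f,H)=(W^T,G^T)$.

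Krawitz [Kr] proved that the two state spaces agree. He conjectured that the rings agree for every $G$, and that for $G=\Gamma$ the full FJRW theory is the Saito–Givental theory of $f$. He expected a stronger statement for every $G$, but noted that the orbifold B-model had not been defined.

**Previous results.**

- The ring conjecture was proved for $G=\Gamma$ and weights less than $1/2$ in [Kr]. Francis, Jarvis, Johnson and Suggs [FJJS] proved it under a condition on $(W,G)$ that holds for sums of loops and Fermat polynomials.
- For $G=\Gamma$, He, Li, Shen and Webb [HLSW] proved the all-genus conjecture unless some chain ends in a square. He, Polishchuk, Shen and Vaintrob [HPSV] removed this exception for the matrix factorization version of the A-model. Both proofs use Teleman's classification of semisimple theories [Te].
- For $G\neq\Gamma$ the theory is in general not semisimple. There are genus-zero formulas for parts of the theory [CR, Gu], and a genus-one formula for the quintic [GR]. Tu [Tu] constructed a categorical genus-zero B-model and matched it with the quintic in the marginal direction. Basalaev [Ba] recently proved a genus-zero mirror theorem for ADE singularities with symmetry groups.

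**New results.** We define the B-model in terms of $f$ and $H$ alone, using the orbifolding formalism of Jarvis, Kaufmann and Kimura [JKK]. An *orbifold theory of $(f,H)$* is a homogeneous $H$-equivariant CohFT, on the usual orbifold state space, whose untwisted genus-zero part is Saito's. The precise statement is Definition 2.1. No twisted-sector invariant is prescribed.

**Theorem A.** *Let $W$ be any invertible polynomial and $G$ any admissible group.*

1. *An orbifold theory of $(W^T,G^T)$ exists and is unique up to isomorphism.*
2. *For a suitable constant normalization of the primitive form, its quotient by $G^T$ is isomorphic to the FJRW CohFT of $(W,G)$.*

**Theorem B.** *For every such pair, the FJRW ring of $(W,G)$ is isomorphic, as a graded Frobenius algebra, to the orbifold Jacobian algebra of $(W^T,G^T)$.*

The orbifold Jacobian algebra is that of [BTW]. It equals the Hochschild cohomology of equivariant matrix factorizations [Sh, BT].

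Theorem A applies to non-semisimple theories such as the Fermat quintic with $G=\langle J\rangle$. It has three further consequences.

- For $G=\Gamma$, the orbifold theory is Saito–Givental theory by [Te, Mi]. So Krawitz's all-genus conjecture holds for FJRW theory without exception.
- If two invertible polynomials have the same weights and $G$ is admissible for both, then their two mirrors have isomorphic quotient CohFTs in all genera.
- The proof uses only properties (A1)–(A6) and (M) of §6. For constructions with properties (A1)–(A6), it therefore reduces the comparison problem for invertible polynomials to genus zero and $G=\Gamma$. For broad sectors this problem is raised in [KL].

Uniqueness is the substance of Theorem A; existence is obtained from the A-model. We do not prove that the categorical constructions, such as [Tu], extend to theories satisfying Definition 2.1. That is now a question about the B-model alone.

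**Method.** We fix a smooth curve with an $H$-cover and let untwisted marked points move on it. The compatible systems of classes that result are determined by a single number in the expected degree, and vanish in lower degrees (§4). A Leray filtration argument then gives uniqueness (§5). A finite Fourier transform turns the FJRW classes into classes on moduli of $H$-covers (§6).

The first step is inspired by conformal blocks and chiral homology [BD]. The last is electromagnetic duality for finite abelian gauge groups; see [FT].

## 2. Definitions

Cohomology has complex coefficients, and the Koszul sign rule is understood. We often use the following fact [De, III, 8.2.7].

**(P)** Let $X$ be a smooth proper Deligne–Mumford stack, $D\subset X$ a closed substack, and $\tilde D\to D$ a surjection from a smooth proper stack. A class on $X$ that vanishes on $\tilde D$ vanishes on $D$, and hence comes from $\mathrm H_c^*(X\setminus D)$.

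### 2.1. State spaces

Let $y_i$ be the variables of $f$, with weights $q_i$. Put $\hat c=\sum(1-2q_i)$; this is also the central charge of $W$. Let $K$ be the group of diagonal symmetries of $f$, acting by $ky_i=k_iy_i$.

The columns of the inverse exponent matrix of $W$ give generators $\rho_i$ of $\Gamma$, with $J=\prod\rho_i$. The rule $\langle\rho_i,k\rangle=k_i$ defines a perfect pairing $\Gamma\times K\to\mathbb C^*$. The group $H=G^T$ is the annihilator of $G$. Admissibility of $G$ is equivalent to $H\subset SL$.

For $h\in K$, let $f^h$ be the restriction of $f$ to the fixed space of $h$. Define a graded $K$-module
$$V_h=\operatorname{Jac}(f^h)\,\xi_h,\qquad \deg\xi_h=\sum_{h_i\ne1}\left(\tfrac12-q_i\right),\qquad k\xi_h=\prod_{h_i\neq1}k_i^{-1}\,\xi_h .$$
Its parity is the number of $i$ with $h_i\ne1$. Write $A=V_1=\operatorname{Jac}(f)$, with maximal ideal $\mathfrak m$.

Let $\mathcal H_\gamma$ be the FJRW sector of $\gamma\in\Gamma$ before taking invariants. Its degree is half the $W$-degree of [Kr], and its parity is $\dim\operatorname{Fix}\gamma$. Krawitz's unprojected mirror map [Kr, §3.3] is an isomorphism
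$$\mathcal H:=\bigoplus_{\gamma\in\Gamma}\mathcal H_\gamma\ \cong\ \bigoplus_{h\in K}V_h\tag{2.1}$$
preserving degree and parity. Under it, $V_h$ is the subspace where $\Gamma$ acts by the character $h$, and $\mathcal H_\gamma$ is the subspace where $K$ acts by $\gamma J^{-1}$. Since $\mathcal H_\gamma$ lies in a single degree, we obtain:

**(D)** The degree of a $K$-eigenvector in $V_h$ is determined by its character.

### 2.2. Saito's structure

We use the homogeneous, $K$-semi-invariant primitive form given by the monomial good basis [HLSW], up to a constant. Changing the constant only rescales the metric. In flat coordinates $t\in A$, the product is
$$a\star_tb=\sum_{m\ge0}\frac1{m!}\mu_{m+2}(a,b,t,\dots,t).$$
Each $\mu_n$ is symmetric and $K$-equivariant, and lowers degree by $n-2$. The coordinate dual to $a$ has degree $1-\deg a$.

Completing squares splits off the variables of weight $1/2$, equivariantly. They contribute nothing to Jacobian rings or to degrees. **In this subsection, in §§3–5, and in Lemmas 7.1 and 8.1, we discard these variables.** Thus $q_i<1/2$ and $f\in(y)^3$. Let $Y\subset A$ be the span of the $y_i$.

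For a polynomial $P(y)$, let $P^\star(t)\in A[[t]]$ be its value computed with $\star_t$. Let $P':A\to A$ be the derivative of $P^\star$ at $t=0$. Then
$$(PQ)'=\mu_3(P,Q,\cdot)+PQ'+QP'.\tag{2.2}$$

Along $t=\sum t_iy_i$, the unfolding in flat coordinates is exactly $f+\sum t_iy_i$, because $\deg(t_it_j)>1$ leaves no room for corrections. Hence
$$(\partial_if)^\star(t)=-t_i\qquad\text{for }t\in Y.\tag{2.3}$$

### 2.3. Orbifold theories

Let $\overline M^H_{g,n}(h_1,\dots,h_n)$ be the stack of admissible $H$-covers of stable curves, with monodromy $h_i$ and a chosen lift at the $i$-th marked point [JKK]. It is smooth and proper. The group $H^n$ acts by changing the lifts. Points with inverse monodromies can be glued. The map forgetting a point of trivial monodromy is the universal covering curve.

**Definition 2.1.** Put $V=\bigoplus_{h\in H}V_h$. An *orbifold theory of $(f,H)$* consists of a nondegenerate supersymmetric form $\eta$ pairing $V_h$ with $V_{h^{-1}}$, together with even linear maps
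$$\Omega:V_{h_1}\otimes\dots\otimes V_{h_n}\to \mathrm H^*\big(\overline M^H_{g,n}(h_1,\dots,h_n)\big)$$
satisfying the following axioms.

- **(O1)** $\Omega$ is $H^n\rtimes S_n$-equivariant.
- **(O2)** Pullback along a gluing map is contraction with $\eta^{-1}$.
- **(O3)** Inserting $1\in A$ is pullback along the forgetful map. In genus zero, $\Omega(v,w,1)=\eta(v,w)$ when the three lifts lie on one connected component of the cover.
- **(O4)** $\Omega(v_1,\dots,v_n)$ has cohomological degree $2\big(\hat c(g-1)+\sum\deg v_i\big)$. Applying $k\in K$ to all inputs multiplies it by $(\det k)^{2g-2}$.
- **(O5)** On trivial covers of genus zero with all lifts on one sheet, $\Omega$ is the genus-zero CohFT of Saito's structure.

An *isomorphism* is a graded $K$-equivariant automorphism of each $V_h$, equal to the identity on $A$, which carries one theory to the other.

The *quotient* has state space $V^H$ and classes $|H|^g\,\pi_*\Omega/\deg\pi$, where $\pi:\overline M^H_{g,n}(h_1,\dots,h_n)\to\overline M_{g,n}$.

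Axioms (O1)–(O3) are those of an $H$-CohFT in [JKK].

## 3. Genus zero with two twisted points

Let $h\in H$ have order $r$. Let $L_m(h)\subset\overline M^H_{0,2+m}(h,h^{-1},1,\dots,1)$ be the component where all lifts lie on one connected component of the cover. Its interior is the hyperplane arrangement complement
$$\{x\in\mathbb P^{m-1}:x_i\ne0,\ x_i^r\ne x_j^r\text{ for }i\neq j\}.$$
We call the classes of an orbifold theory on the spaces $L_m(h)$ its *local classes*.

For $a\in A$ and $h$-invariant $t$, define $C_a(t)\in\operatorname{End}V_h$ by
$$\eta(C_a(t)v,w)=\sum_{m\ge0}\frac1{r^m\,m!}\int_{L_{m+1}(h)}\Omega(v,w,a,t,\dots,t).$$
By (O1), $C_{ha}=C_a$, and $\partial_aC_b=\partial_bC_a$ for $h$-invariant $a,b$. Moreover,
$$C_aC_b=C_{a\star_tb}.\tag{3.1}$$

To see (3.1), integrate over the fibres at $0$ and $1$ of the forgetful map $L_{m+2}(h)\to L_2(h)=\mathbb P^1$. Both fibres are reduced. Over $0$, a node of monodromy $h$ separates $a$ from $b$. Over $1$, the two points lie on one sheet of an untwisted tail. Each further point on that tail has $r$ choices of sheet, which cancels its factor $1/r$.

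**Proposition 3.1.**

(a) *The operators $C_a(0)$ make $V_h$ an $A$-module isomorphic to $\operatorname{Jac}(f^h)$, generated by $\xi_h$.*

(b) *Any two orbifold theories have the same metric and local classes, after an isomorphism is applied to one of them.*

*Proof.* Let $I=\{i:h_i=1\}$ and $C_i=C_{y_i}$, so that $C_i=0$ for $i\notin I$. First restrict to the slice $t=\sum_{i\in I}t_iy_i$. There everything is polynomial in $t$, by homogeneity.

(a) By (3.1) and (2.3), $V_h[t]$ is a graded module over $\mathbb C[y_i:i\in I]$, with $t_i$ acting as $-\partial_if^h$. It is finite and free over $\mathbb C[t]$, so it has maximal depth. By the Auslander–Buchsbaum formula it is free over $\mathbb C[y_i:i\in I]$. Its rank is one, since $\dim V_h=\dim\operatorname{Jac}(f^h)$. The lowest-degree vector $\xi_h$ is a generator.

(b) Give $z$ degree one. The operators $p_i=z\partial_{t_i}+C_i$, for $i\in I$, commute on $V_h[t,z]$. By the proof of (a) and graded Nakayama, this module is free over $\mathbb C[p,z]$ with generator $\xi_h$.

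Since $\deg t_i<1$, the polynomial expressing $t_i\xi_h$ does not involve $z$. It is therefore $-\partial_if^h(p)$. Thus $t_i$ acts on $\mathbb C[p,z]$ as
$$-\partial_if^h(p)-z\,\partial/\partial p_i .$$
This description, the Gauss–Manin system of $f^h$, does not depend on the theory.

Two theories are therefore related on the slice by a graded, $K$-equivariant, invertible matrix $\phi=\sum_{l=0}^L\phi_l(t)z^l$, with $\phi_L\ne0$ and
$$z\partial_{t_i}\phi=\phi C_i-C_i'\phi .$$
The coefficient of $z^{L+1}$ shows that $\phi_L$ is constant. It is $K$-equivariant and lowers degree by $L$, so $L=0$ by (D). (Equivariance is used in the same way in [Tu].) We may thus assume $C_i=C_i'$ on the slice.

We extend off the slice as in [HM]. Let $\mathfrak a$ be its ideal, and suppose $C_i\equiv C'_i \bmod\mathfrak a^l$ for all $i$. The $y_i$ generate $(A[[t]],\star)$ over $\mathbb C[[t]]$, so $C_a\equiv C_a'\bmod \mathfrak a^l$ for all $a$. For a direction $a$ transverse to the slice and $i\in I$,
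$$\partial_a(C_i-C'_i)=\partial_{t_i}(C_a-C'_a)\equiv0\bmod\mathfrak a^l.$$
Hence $C_i\equiv C_i'\bmod\mathfrak a^{l+1}$, and by induction $C=C'$.

The form $\eta$ is homogeneous and satisfies $\eta(av,w)=\eta(v,aw)$. By (a), it is determined on $V_h\otimes V_{h^{-1}}$ up to a scalar. Rescaling the sectors makes the metrics equal. Then all integrals over the $L_m(h)$ agree: those with $h$-invariant inputs are given by $C$, and the others vanish by (O1).

By induction on $m$ and (P), the difference of two local classes comes from the compactly supported cohomology of the interior. For an arrangement complement, $\mathrm H^j_c$ has weights less than $j$ except in the top degree. So the difference has top degree. Its integral is zero, so it vanishes. ∎

## 4. Moving points on a fixed curve

Fix the metric and local classes of an orbifold theory. Let $\mathbf b$ be a pointed cover of a smooth curve, of stable type $(g,n)$ and with monodromies $h_1,\dots,h_n$.

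Add $m$ *moving points* of trivial monodromy, and let $X_m=X_m(\mathbf b)$ be the fibre over $\mathbf b$ of the map that forgets them. This is a smooth projective variety. Up to the action of $H^m\rtimes S_m$, its boundary divisors are the images of gluing maps
$$X_{m'}\times L_l(h)\to X_m,\qquad m'<m,\tag{4.1}$$
which attach a sphere at a moving point or at one of the $n$ fixed points.

A *block of excess $d$* on $\mathbf b$ is a sequence of linear maps
$$\delta_m:V_{h_1}\otimes\dots\otimes V_{h_n}\otimes A^{\otimes m}\to \mathrm H^*(X_m),\qquad m\geq0,$$
with the following properties.

- On homogeneous inputs of total degree $w$, the value has cohomological degree $2(\hat c(g-1)+w)+d$. We call $w$ the *weight*.
- The map $\delta_m$ is $H^m\rtimes S_m$-equivariant, and inserting $1$ at a moving point is pullback.
- The pullback of $\delta_m$ along (4.1) is the contraction of $\delta_{m'}$ with the local class.

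Restricting $\Omega$ gives a block $\Omega|_{\mathbf b}$ of excess zero.

Choose a connected component $E$ of the cover, with stabilizer $H'\subset H$ and point class $\omega\in \mathrm H^2(E)$. One component of $X_m$ maps birationally onto $E^m$ by the evaluation maps. Integrating over that component defines *correlators*
$$\langle v;(a_1\alpha_1)\cdots(a_m\alpha_m)\rangle=\int\delta_m(v,a_1,\dots,a_m)\prod_l \mathrm{ev}_l^*\alpha_l .$$
Here $v=(v_1,\dots,v_n)$, and $a\alpha$ denotes $a\otimes\alpha\in A\otimes \mathrm H^*(E)$. Correlators are supersymmetric in the moving insertions and depend only on their images in the $H'$-coinvariants. An insertion $1\otimes\alpha$ multiplies a correlator by $\int_E\alpha$.

Let
$$U=(Y\otimes \mathrm H^1(E))_{H'},$$
and let $\Theta$ be the product of a basis of $U$. Let $f^{H'}$ be the restriction of $f$ to the $H'$-fixed variables, and let $s$ be a monomial spanning the socle of $\operatorname{Jac}(f^{H'})$. With $\xi=(\xi_{h_1},\dots,\xi_{h_n})$, put
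$$Z(\delta)=\langle\xi;(s\omega)\,\Theta\rangle .$$

**Theorem 4.1.** *Every block of negative excess is zero. A block of excess zero with $Z(\delta)=0$ is zero. In particular, the blocks of excess zero form a space of dimension at most one.*

*Proof.* Let $\delta\neq0$ be a block of excess $d$.

**Step 1: some correlator is nonzero.** Take $m$ minimal with $\delta_m\ne0$. By equivariance we may work on the component over $E^m$. The values of $\delta_m$ vanish on the boundary divisors. By (P) they come from the compactly supported cohomology of the interior, so they are pulled back from $E^m$. Poincaré duality on $E^m$ gives a nonzero correlator.

**Step 2: two relations.** Consider the pullback of the diagonal $\Delta\subset E\times E$ by two evaluation maps. It consists of the divisors where both points lie on one sheet of an untwisted tail, each with multiplicity one, and of divisors where both lie on a sphere attached at a fixed point.

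Write $\Delta_*\alpha=\sum\alpha'\otimes\alpha''$ and $\mathrm{Nm}=\sum_{h\in H'}h$. For $x_l\in A\otimes \mathrm H^*(E)$, we obtain
$$\sum\Big\langle v;(a\alpha')(b\alpha'')\prod_l x_l\Big\rangle=\sum_S\pm\Big\langle v;\mu_{|S|+2}\big(a\alpha,b,(\mathrm{Nm}\,x_l)_{l\in S}\big)\prod_{l\notin S}x_l\Big\rangle+\mathcal C.\tag{4.2}$$
Here $S$ is the set of other points on the tail, and $\mathrm{Nm}$ sums over their sheets. The maps $\mu$ are extended by the cup product of $E$, and the signs are Koszul signs.

The term $\mathcal C$ collects the spheres attached at fixed points. It vanishes if $\deg\alpha>0$, since the two evaluation maps are constant on those divisors. Both $\mathcal C$ and the terms with $S\ne\emptyset$ involve the integral of a local class over a space of positive dimension. They are therefore combinations of correlators of smaller weight.

Similarly, pull back a point of $E$ lying over the $j$-th fixed point. For some $h\in H$ depending only on $j$, this gives
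$$\langle v;(a\omega)X\rangle=\langle v_1,\dots,(ha)v_j,\dots,v_n;X\rangle+\text{correlators of smaller weight}.\tag{4.3}$$
The extra terms vanish if all factors of $X$ lie in $A\otimes \mathrm H^{\ge1}(E)$.

**Step 3: reduction to generators.** Take a nonzero correlator of minimal weight. At that weight the lower terms in (4.2) and (4.3) vanish. By (4.3) and Proposition 3.1(a), we may replace $v$ by $\xi$. By (4.2), we may split any insertion $(ab)\alpha$ in two. Repeating this gives a nonzero correlator with $v=\xi$ and all moving insertions in $Y\otimes \mathrm H^*(E)$.

We can therefore choose a shortest product $T$ of elements $y_i\otimes1$ for which
$$\ell(X)=\langle\xi;TX\rangle$$
is not identically zero on products $X$ of elements of $A\otimes \mathrm H^{\ge1}(E)$. In (4.2) with $\deg\alpha>0$, every term in which $S$ meets $T$ then vanishes.

**Step 4: the Jacobian relations.** Taking $\alpha=\omega$ in (4.2) gives $\ell((a\omega)(b\omega)X)=\ell((ab\,\omega)X)$. We may thus regard $\ell$ as a functional on
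$$A\otimes\textstyle\bigwedge(A\otimes \mathrm H^1(E))_{H'},$$
with $a\omega$ acting as multiplication by $a$ on the first factor. If $H'$ moves $y_i$, then $y_i\omega$ vanishes in the coinvariants. So $\ell$ factors through $\operatorname{Jac}(f^{H'})$ in the first factor.

For $\alpha\in \mathrm H^1(E)$ and a linear map $\phi:A\to A$, let $D_\alpha[\phi]$ be the $A$-linear odd derivation with
$$D_\alpha[\phi](c\beta)=\sum_{h\in H'}\Big(\int_E\alpha\cup h\beta\Big)\phi(hc).$$
We have $\Delta_*\alpha=\alpha\otimes\omega+\omega\otimes\alpha$. In (4.2), the set $S$ must now be empty or consist of one odd insertion. Thus
$$\ell\big(b\,(a\alpha)X+a\,(b\alpha)X\big)=\ell\big((ab\,\alpha)X+D_\alpha[\mu_3(a,b,\cdot)]X\big).$$
By (2.2) and induction on monomials, every polynomial $P$ satisfies
$$\sum_j\ell\big(\partial_jP\,(y_j\alpha)X\big)=\ell\big((P\alpha)X\big)+\ell\big(D_\alpha[P']X\big).\tag{4.4}$$

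This identity removes odd factors outside $U$ one at a time. Hence $\ell$ is nonzero on $A\otimes\bigwedge U$. Choose a homogeneous $a\in A$ of maximal degree such that $\ell_a=\ell(a\,\cdot)$ is nonzero on $\bigwedge U$.

Apply (4.4) with $P=\partial_if$ and with $aX$ in place of $X$, where $X\in\bigwedge U$. The left side vanishes by maximality of $a$, since $\partial_i\partial_jf\in\mathfrak m$. Also $P=0$ in $A$. Therefore
$$\ell_a\big(D_\alpha[(\partial_if)']X\big)=0.$$
By (2.3), $(\partial_if)'(y_j)=-\delta_{ij}$. By Poincaré duality on $E$, these derivations of $\bigwedge U$ span all contractions by elements of $U^*$. So $\ell_a$ vanishes below the top exterior power, and
$$\langle\xi;T\,(a\omega)\,\Theta\rangle\neq0.\tag{4.5}$$

**Step 5: the degree count.** Let $n_i$ be the number of $h_j$ that move $y_i$. By the Euler characteristic formula for a rank-one local system, the part of $U$ belonging to $y_i$ has dimension
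$$u_i=\begin{cases}2g&\text{if }H'\text{ fixes }y_i,\\ 2g-2+n_i&\text{otherwise.}\end{cases}$$
The integrand in (4.5) must have top degree. This gives
$$d=\sum_{y_i\in T}(2-2q_i)+\sum_i(1-2q_i)u_i-2\deg a-2\hat c(g-1)-2\sum_j\deg\xi_{h_j}.$$
Since $\deg s$ is the sum of $1-2q_i$ over the $H'$-fixed variables, this simplifies to
$$d=\sum_{y_i\in T}(2-2q_i)+2(\deg s-\deg a).$$
The image of $a$ in $\operatorname{Jac}(f^{H'})$ is nonzero, so $\deg a\le\deg s$ and $d\ge0$. If $d=0$, then $T$ is empty and that image is a multiple of $s$. In that case (4.5) says $Z(\delta)\ne0$. ∎

## 5. Reconstruction

**Lemma 5.1.** *Let $\mathbf b_0$ be a nodal cover glued from smooth covers $\mathbf b_1,\dots,\mathbf b_r$. Suppose a class on $\overline M^H_{g,n+m}$ vanishes on $\prod_i X_{m_i}(\mathbf b_i)$ for every distribution of the $m$ moving points. Then it vanishes on $X_m(\mathbf b)$ for every smooth $\mathbf b$ in the connected component of $\mathbf b_0$.*

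*Proof.* These products cover the fibre over $\mathbf b_0$, so the class vanishes on that fibre by (P). It vanishes on nearby fibres by proper base change, and on all smooth fibres over the component by local constancy. ∎

**Proposition 5.2.** *Suppose two orbifold theories have the same metric, the same local classes, and the same blocks on all covers of type $(0,3)$. Then they are equal.*

*Proof.* We show, by induction on $3g-3+n$, that they agree on $\overline M^H_{g,n+m}$ for every $m$, whenever the last $m$ inputs lie in $A$. The initial case is the hypothesis.

Let $\overline B$ be a connected component of $\overline M^H_{g,n}$ of positive dimension. Its locus $B$ of smooth covers is connected and noncompact. Let $\pi_m:\mathcal X_m\to\overline B$ be the family with $m$ moving points, and let $\delta_m$ be the difference of the two theories on $\mathcal X_m$.

The preimage of $\overline B\setminus B$ is covered by gluing maps to whose factors the inductive hypothesis applies. By (O2) and (P), the values of $\delta_m$ lie in
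$$\mathcal I^j_m=\operatorname{im}\big(\mathrm H_c^j(\pi_m^{-1}B)\to \mathrm H^j(\mathcal X_m)\big).$$
Give this space the filtration induced by the Leray filtration of $\mathrm H_c^j$. For a local system $\mathcal R$ on $B$, put
$$I^p(\mathcal R)=\operatorname{im}\big(\mathrm H_c^p(B,\mathcal R)\to \mathrm{IH}^p(\overline B,\mathcal R)\big).$$
This is an additive functor, and $I^0=0$ because $B$ is connected and noncompact.

The map $\pi_m$ is projective, and smooth over $B$. Put $\mathcal R^q_m=R^q\pi_{m*}\mathbb C|_B$. By the decomposition theorem [BBD], $R\pi_{m*}\mathbb C$ is the sum of the shifted intersection complexes of the $\mathcal R_m^q$ and a complex supported on the boundary. Hence
$$\operatorname{Gr}^p\mathcal I_m^j=I^p(\mathcal R_m^{j-p})$$
as quotients of $\mathrm H^p_c(B,\mathcal R_m^{j-p})$. In particular, this identification is compatible with pullback along maps over $\overline B$.

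Suppose $\delta\ne0$. Let $p$ be the largest integer such that all values of all $\delta_m$ lie in filtration level $p$. Then $p\ge1$, and the images $\bar\delta_m$ in $\operatorname{Gr}^p$ are not all zero.

For each $M$, the conditions defining a block of excess $-p$, truncated to $m\le M$, cut out the kernel $\mathcal K_M$ of a map of finite-rank local systems on $B$. Those local systems are semisimple [De, II, 4.2.6], so $I^p$ preserves this kernel. The two theories share their local classes, so $\delta$ satisfies the same linear conditions as a block. Thus
$$(\bar\delta_m)_{m\le M}\in I^p(\mathcal K_M).$$

By Theorem 4.1, the stalks of the $\mathcal K_M$ have inverse limit zero. They are finite-dimensional, so for each $M$ some transition map $\mathcal K_{M'}\to\mathcal K_M$ is zero. Hence every $\bar\delta_m$ vanishes, a contradiction. ∎

**Proposition 5.3.** *Suppose an orbifold theory $\Omega$ has nonzero blocks on all smooth covers of types $(0,3)$ and $(0,4)$. Then every orbifold theory $\Omega'$ is isomorphic to it.*

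*Proof.* Identify the metrics and local classes by Proposition 3.1. By Theorem 4.1, on each such cover $\Omega'|_{\mathbf b}$ is a unique scalar multiple of $\Omega|_{\mathbf b}$.

The scalar is locally constant in $\mathbf b$. By (O1), it is independent of the lifts and symmetric in the marked points. An abelian cover of a pointed sphere is determined by its monodromies, so the scalar depends only on these.

Write $c(h_1,h_2)$ for the scalar with monodromies $h_1,h_2,(h_1h_2)^{-1}$. Then $c$ is symmetric, and $c(1,h)=c(h,h^{-1})=1$. Apply Lemma 5.1 to two degenerations of a four-pointed sphere. The four-point scalar equals both sides of
$$c(h_1,h_2)\,c(h_1h_2,h_3)=c(h_2,h_3)\,c(h_1,h_2h_3).$$
Taking $h_3=h_2^{-1}$ shows that $c$ never vanishes.

Thus $c$ is a symmetric cocycle with values in the divisible group $\mathbb C^*$. So $c(h_1,h_2)=\kappa(h_1)\kappa(h_2)/\kappa(h_1h_2)$ for some $\kappa$, with $\kappa(1)=\kappa(h)\kappa(h^{-1})=1$. Rescaling each $V_h$ by $\kappa(h)$ preserves the metric and local classes and makes $c=1$. Now apply Proposition 5.2. ∎

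## 6. The Fourier transform of FJRW theory

A $W$-structure is a principal bundle under $\Gamma\cdot\mathbb C^*$, with $\mathbb C^*$ acting by the weights, whose line bundle associated with $W$ is identified with $\omega_{\log}$. A *rigidification* at a marked point of sector $\gamma$ is a frame lying over $dz/z$, taken modulo $\gamma$. Rigidified points with inverse sectors are glued using a fixed element of the weighted $\mathbb C^*$ that sends $W$ to $-W$.

The virtual cycles on the moduli of rigidified $W$-curves give, by Poincaré duality, maps
$$\Lambda:\mathcal H_{\gamma_1}\otimes\dots\otimes\mathcal H_{\gamma_n}\to \mathrm H^*\big(\overline{\mathcal W}^{\rm rig}_{g,n}(\gamma_1,\dots,\gamma_n)\big).$$
We use the following properties, from [FJR2, §6.2, Theorem 6.2.1] and [FJR1, §§2 and 4].

- **(A1)** $\Lambda(v_1,\dots,v_n)$ has degree $2(\hat c(g-1)+\sum\deg v_i)$. The moduli space is nonempty exactly when $\prod\gamma_i=J^{2g-2+n}$.
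- **(A2)** $\Lambda$ is $\Gamma^n\rtimes S_n$-equivariant, where $\Gamma^n$ changes the rigidifications.
- **(A3)** Pullback along gluing is contraction with the inverse of the pairing $\eta$ on $\mathcal H$.
- **(A4)** Inserting $1\in\mathcal H_J$ is pullback along the forgetful map. In genus zero, $\Lambda(v,w,1)=\eta(v,w)$ when the first two rigidifications match along the cylinder between them.
- **(A5)** The classes of a disjoint sum $W_1\oplus W_2$ are the cup products of those of $W_1$ and $W_2$.
- **(A6)** The CohFT of $(W,G)$ is obtained on $\bigoplus_{\gamma\in G}\mathcal H_\gamma^G$ by restricting $\Lambda$ to structures with group $G\cdot\mathbb C^*$ and applying $|G|^g\pi_*/\deg\pi$. It is unchanged under deformation of $W$ through nondegenerate $G$-invariant polynomials of the same weights.

Consider also the following statement.

**(M)** The genus-zero theory of $(W,\Gamma)$ is isomorphic to Saito's structure of $f$, suitably normalized, by a graded $K$-equivariant map.

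By [HLSW], (M) holds if no chain of $W$ ends in a square; Fermat summands $x^2$ are allowed. We prove the remaining cases in §7.

**Proposition 6.1.** *If (M) holds for $W$, then for every admissible $G$ there is an orbifold theory of $(f,G^T)$ whose quotient is the FJRW theory of $(W,G)$.*

*Proof.* **Classes as functions.** Both $\overline{\mathcal W}^{\rm rig}_{g,n}$ and $\overline M^H_{g,n}$ are smooth stacks, proper and quasi-finite over $\overline M_{g,n}$, and étale over $M_{g,n}$. The cohomology of each is therefore $\mathrm H^*(\overline M_{g,n},j_*\mathcal F)$. Here $j$ is the inclusion of $M_{g,n}$, and $\mathcal F$ is the local system of functions on the fibres.

A linear map between these function spaces that is natural under diffeomorphisms thus induces a degree-preserving map on cohomology. A map of sheaves into $j_*\mathcal F$ is determined on $M_{g,n}$. So compatibility with gluing and forgetful maps can also be checked on functions, using topological gluing of surfaces. We accordingly write classes as functions on the fibres.

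**The transform.** Let $\Sigma$ be the real blow-up of a smooth curve at its marked points. Let $\Pi$ consist of one point on each boundary circle, and put $\nu(\Sigma)=|\mathrm H^1(\Sigma,\Pi;\Gamma)|^{1/2}$. For connected $\Sigma$, this equals $|\Gamma|^{g-1+n}$ if $n>0$ and $|\Gamma|^g$ if $n=0$.

Let $\sigma$ run over the $W$-structures on $\Sigma$ framed at $\Pi$. When they exist, they form a torsor under $\mathrm H^1(\Sigma,\Pi;\Gamma)$. Since $J\in G$, we have $\Gamma\mathbb C^*/G\mathbb C^*=\Gamma/G$. So $\sigma$ induces a class
$$\bar\sigma\in \mathrm H^1(\Sigma,\Pi;\Gamma/G),$$
which is trivial exactly for the framed structures with group $G\mathbb C^*$.

The dual of this group is $\mathrm H_1(\Sigma,\Pi;H)$. An element $\lambda$ of it defines a pointed $H$-cover: cut the trivial cover along $\lambda$, reglue by the coefficients, and choose the lifts using the trivialization on $\partial\Sigma\setminus\Pi$. By Lefschetz duality, each cover trivialized on $\partial\Sigma\setminus\Pi$ arises exactly once.

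For inputs in $\mathcal H^G=V$, define
$$\Omega(\lambda)=\frac1{\nu(\Sigma)}\sum_\sigma\langle\bar\sigma,\lambda\rangle\,\Lambda(\sigma).\tag{6.1}$$
This formula is natural under diffeomorphisms, including boundary twists. It therefore defines a map from functions on rigidified $W$-curves to functions on pointed covers.

**Equivariance.** Changing the $i$-th lift by $k\in H$ adds the $i$-th boundary circle, with coefficient $k^{\pm1}$, to $\lambda$. This multiplies (6.1) by $\langle\gamma_i,k\rangle^{\pm1}=\langle\gamma_iJ^{-1},k\rangle^{\pm1}$. We choose the sign convention for regluing so that this is (O1).

By (A2), the sum over frames at the $i$-th point kills an input unless its $\Gamma$-character is $h_i^{\pm1}$, where $h_i$ is the monodromy. This second sign is uniform. We absorb it using the isomorphism $V_h\cong V_{h^{-1}}$ of graded $K$-modules.

**Gluing and unit.** Glue two boundary circles of $\Sigma$, matching their base points, to obtain $\Sigma'$. A cycle $\lambda$ with inverse monodromies there gives a cycle $\lambda'$ defining the glued cover. A structure $\sigma$ with inverse sectors there glues to a structure $\sigma'$.

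The gluing element lies in $\mathbb C^*$, so $\langle\bar\sigma,\lambda\rangle=\langle\bar\sigma',\lambda'\rangle$. The map $\sigma\mapsto\sigma'$ is onto. Its fibres have $\nu(\Sigma)/\nu(\Sigma')$ elements: this is $|\Gamma|$ if $\Sigma'$ has boundary, and $1$ otherwise. Hence (A3) gives (O2). The terms of $\eta^{-1}$ outside $V\otimes V$ drop out, by the previous paragraph.

The same count for filling in a boundary circle of sector $J$ gives the first part of (O3). For the second part, take $\lambda$ supported on an arc joining the first two points. By (A2) and (A4), each of the $|\Gamma|^2$ contributing terms is $\eta(v,w)$, while $\nu(\Sigma)=|\Gamma|^2$.

**The remaining axioms.** Axiom (O4) follows from (A1) and (2.1). For $\lambda=0$, formula (6.1) is the CohFT of $(W,\Gamma)$. So (M) gives (O5).

**The quotient.** Its state space is $V^H=\bigoplus_{\gamma\in G}\mathcal H_\gamma^G$. For $n>0$, Fourier inversion and $|\Gamma|=|G||H|$ show that its classes are
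$$|H|^{1-g-n}\sum_\lambda\Omega(\lambda)=|G|^{1-g-n}\sum_{\bar\sigma\text{ trivial}}\Lambda(\sigma).$$
There are $|G|^{2g+n-1}$ framed structures with group $G\mathbb C^*$ and given allowed sectors. The right side is therefore $|G|^g$ times their average, which is the class in (A6). The case $n=0$ follows by inserting the unit. ∎

## 7. Chains ending in a square

Differentiating associativity at $t=0$ gives, in any Frobenius manifold,
$$\mu_3(ab,c,d)+c\,\mu_3(a,b,d)=\mu_3(a,bc,d)+a\,\mu_3(b,c,d).\tag{7.1}$$

**Lemma 7.1.** *Consider a homogeneous $K$-equivariant formal Frobenius structure on $A$, with flat unit, whose product at the origin is that of $\operatorname{Jac}(f)$. If the ring $(A[[t]],\star)$ is regular, then the structure is isomorphic to Saito's, up to scaling the metric.*

*Proof.* Let $\epsilon:A\to\mathbb C$ be the augmentation. The ring is a quotient of $\mathbb C[[t,y]]$ by relations deforming the $\partial_if$. Their linear parts are $-\epsilon(\partial_if)'(t)$, and regularity means that these are independent.

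For $a,b,c,d\in\mathfrak m$, two applications of (7.1) give $\epsilon\mu_3(a,b,cd)=\epsilon\mu_3(ab,c,d)$. With (2.2), this yields
$$\epsilon(\partial_if)'(cd)=\epsilon\mu_3(\partial_if,c,d)=0.$$
Regularity is therefore equivalent to invertibility of the matrix
$$\big(\epsilon(\partial_if)'(y_j)\big)_{i,j}.\tag{7.2}$$

It follows that the ring on the slice $t\in Y$ is $\mathbb C[y]$. As in Proposition 3.1, $t_i$ acts on $A[t,z]=\mathbb C[p,z]$ as $\theta_i(p)-z\partial/\partial p_i$ for some polynomials $\theta_i$. The $t_i$ commute, so $\theta_i=-\partial_i\tilde f$ for a $K$-invariant polynomial $\tilde f$ of weight one, with $\operatorname{Jac}(\tilde f)=A$.

By (D), $A$ has no invariants of degree one. So every invariant polynomial of weight one lies in the Jacobian ideals of $f$ and of $\tilde f$. Both therefore have open orbits in the space of such polynomials, under equivariant weighted-homogeneous coordinate changes. Two open orbits coincide, so $\tilde f$ is equivalent to $f$.

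Transport Saito's structure to $\tilde f$. It and the given structure both satisfy (2.3) for $\tilde f$. The proof of Proposition 3.1(b), with $h=1$, shows that their operators $C_a(t)$ agree. In that argument the $C_i$ still determine $C_a$, because $C_a$ commutes with them, the vector $1$ is cyclic, and $C_a1=a$. The metrics are proportional because the socle is one-dimensional. ∎

**Proposition 7.2.** *Statement (M) holds for every invertible $W$.*

*Proof.* Under disjoint sums, the rings at the origin form a tensor product and the matrix (7.2) is block diagonal. It thus suffices to verify the hypotheses of Lemma 7.1 for
$$W=x_1^{a_1}x_2+\dots+x_n^ax_{n+1}+x_{n+1}^2,\qquad f=f_0+y_{n-1}u^a+uv^2 .$$
Here $f_0$ is the transposed chain in $y_1,\dots,y_{n-1}$. If $n=1$, put $f_0=0$ and $y_0=1$.

Replace the monomial $x_n^ax_{n+1}$ by $x_n^{2a}$. The new polynomial $W_1$ has the same weights and satisfies (M). The group $\Gamma$ has index two in its maximal group. By (A6) and Proposition 6.1, the theory of $(W,\Gamma)$ is the quotient of an orbifold theory of
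$$f_1=f_0+y_{n-1}w^{2a}+\tilde w^2$$
by the involution $h$ that negates $w$ and $\tilde w$. Put $u=w^2$ and $v=\xi_h$. By (2.1), these lie in the sectors $\rho_nJ$ and $\rho_{n+1}J$ of $W$.

Work to first order along the untwisted deformation $f_1+\sum_{i<n}t_iy_i+\tau w^2$. Its $w$-derivative is $2w\Phi$, where
$$\Phi=a\,y_{n-1}u^{a-1}+\tau .$$
The annihilator of $w$ in the deformed Jacobian ring is generated by $\Phi$, since the partial derivatives form a regular sequence.

We have $\eta(v\star v,b)=\eta(C_bv,v)$ and $C_w=0$. Hence $v\star v$ is a multiple of $\Phi$. The factor is constant by homogeneity, and nonzero by Proposition 3.1(a). After rescaling $v$, we have the relations
$$\partial_{y_i}f+t_i=0,\qquad v\star v=-\Phi,\qquad u\star v=0.\tag{7.3}$$
At the origin these are the Jacobian relations of $f$. By a dimension count, the ring there is $\operatorname{Jac}(f)$, compatibly with degrees and $K$-characters.

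By degree, $\mu_3(u,v,v)=c\cdot1$ for a constant $c$. Relations (7.3) give $v\star v\star v=-\tau v$, so
$$cv+\mu_3(v^2,v,u)=-v.$$
On the other hand, apply (7.1) to $(u,v,v,v)$. Since $uV_h=0$, it gives $cv=\mu_3(u,v^2,v)$. Thus $c=-1/2$.

Now also deform in the direction $v$, with parameter $t_v$. To first order, the last relation in (7.3) becomes $u\star v=-t_v/2$. The others change only by elements of $t_vV_h$, which lie in the square of the maximal ideal. So on this $(n+1)$-dimensional slice, the maximal ideal is generated by the $n+1$ elements $y_i,u,v$, and the ring is regular. This ring is the quotient of $(A[[t]],\star)$ by a regular sequence, so the latter is regular too. ∎

## 8. Nonvanishing and the proof of Theorem A

It remains to check the hypothesis of Proposition 5.3 for the theory (6.1).

**Lemma 8.1.** *If $H$ is cyclic, every orbifold theory has a nonzero block on every smooth cover of type $(g,0)$ with $g\ge2$.*

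*Proof.* First consider an unramified cover of a genus-one curve, obtained from the trivial cover by regluing along one nonseparating circle by $k\in H$. By (O2) and (O3), the degree-zero class $\Omega(1,\dots,1)$ equals $\operatorname{tr}(k^{\pm1}|A)$. The Koszul resolution gives
$$\operatorname{tr}(k|A)=\lim_{x\to1}\prod_i\frac{1-k_i^{-1}x^{1-q_i}}{1-k_ix^{q_i}}\neq0 .$$
By Theorem 4.1, $Z\ne0$ on such a cover, with any positive number of marked points.

Now let $\mathbf b$ have type $(g,0)$. Every first cohomology class with cyclic coefficients is a multiple of the reduction of a primitive integral class. So $\mathbf b$ is also obtained by regluing along one nonseparating circle.

Degenerate $\mathbf b$ to a cover $\mathbf b_0$ of type $(1,g-1)$, with a trivially covered elliptic tail $\mathbf b_1$ at each marked point. The curve $E$ degenerates to a curve of compact type, so its first cohomology extends over the degeneration. With the evident notation, $U=U_0\oplus U_1^{\oplus(g-1)}$.

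Represent a basis of $U$ by classes supported on single components, and extend $\omega$ by a point on the central component. Only one distribution of the moving points then contributes on the special fibre. By (O2),
$$Z(\Omega|_{\mathbf b})=\pm\sum\langle e_1,\dots,e_{g-1};(s\omega)\Theta_0\rangle_{\mathbf b_0}\prod_j\langle e_j^\vee;\Theta_1\rangle_{\mathbf b_1},$$
where $e_j,e_j^\vee$ run over dual homogeneous bases of $A$.

By degree, a tail factor vanishes unless $e_j^\vee$ lies in the socle. In that case $e_j$ is a multiple of $1$, and by (4.3) the tail factor is a nonzero multiple of $Z(\Omega|_{\mathbf b_1})$. So $Z(\Omega|_{\mathbf b})$ is a nonzero multiple of $Z(\Omega|_{\mathbf b_0})\,Z(\Omega|_{\mathbf b_1})^{g-1}$, which is nonzero. ∎

**Proposition 8.2.** *For every $(W,G)$, the theory (6.1) has a nonzero block on every smooth cover of type $(g,0)$ with $g\ge2$.*

*Proof.* Fix the base curve $C$. Let $\mathcal S_m(W)$ be the fibre over $C$ of the moduli space of unrigidified $m$-pointed $W$-curves. On $\Gamma$-invariant inputs, $\Lambda$ descends to $\mathcal S_m(W)$. The group $\mathrm H^1(C;\Gamma)$ acts on this space by twisting. Let
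$$\Xi(W)\subset \mathrm H_1(C;K)$$
be the set of its characters that occur in these classes, for some $m$ and some inputs.

For fixed distinct points and allowed sectors, the $W$-structures form a torsor under $\mathrm H^1(C;\Gamma)$. Restrict (6.1) to pointings of the cover given by $\lambda\in \mathrm H_1(C;H)$. On functions on this torsor, the transform is injective on the $\lambda^{-1}$-isotypic line and zero on the other isotypic lines. Injections of local systems with finite monodromy split. Hence the block on $\lambda$ is nonzero if and only if $\lambda^{-1}\in\Xi(W)$.

Next we show that
$$\Xi(W_1\oplus W_2)=\Xi(W_1)\times\Xi(W_2).\tag{8.1}$$
The inclusion $\subset$ follows from (A5). For the reverse inclusion, put the inputs for $W_1$ and $W_2$ at disjoint sets of points, each tensored with the other unit. By (A4) and (A5), the resulting class is the pullback of an external product along
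$$\mathcal S_{m_1+m_2}(W_1\oplus W_2)\to\mathcal S_{m_1}(W_1)\times\mathcal S_{m_2}(W_2).$$
On the chosen sectors this map is an equivariant surjection of smooth proper stacks. So pullback is injective, which proves (8.1).

If $W$ is a single Fermat, chain or loop polynomial, then $K$ is cyclic. The group $\{(k,k^{-1}):k\in K\}$ lies in $SL$, so it is dual to an admissible group of $W\oplus W$. Lemma 8.1 gives $(\lambda,\lambda^{-1})\in\Xi(W\oplus W)$ for every $\lambda\in \mathrm H_1(C;K)$. By (8.1), $\Xi(W)=\mathrm H_1(C;K)$. Applying (8.1) again gives the same equality for every invertible $W$. ∎

**Proof of Theorem A.** Propositions 6.1 and 7.2 give an orbifold theory $\Omega$ whose quotient is the FJRW theory.

Suppose its block vanished on a smooth cover of type $(0,n)$, with $n=3$ or $4$. Glue this cover at all $n$ points to one with the inverse monodromies. By (O2) and Lemma 5.1, the block would vanish on a smooth cover of type $(n-1,0)$. This contradicts Proposition 8.2. So Proposition 5.3 gives uniqueness.

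Finally, multiplying the metric by $c$ and the genus-$g$ classes by $c^{1-g}$ shows that part 1 holds for every normalization. ∎

## 9. Proof of Theorem B

We compare two algebra structures on the whole space (2.1).

**The B-model algebra.** By [Sh, BT], $\bigoplus_{h\in K}V_h$ is a $K$-graded, $K$-equivariant associative superalgebra, with the following properties.

- Each $V_h$ is the $A$-module $\operatorname{Jac}(f^h)\xi_h$, and $\xi_h\xi_{h^{-1}}\ne0$.
- Disjoint sums of polynomials give tensor products of algebras.
- For $v\in\mathcal H_\gamma$ and $w\in V_h$,
$$vw=(-1)^{|v||w|}\langle\gamma J^{-1},h\rangle^{-1}\,wv.\tag{9.1}$$

The orbifold Jacobian algebra of $(f,H)$ is the subalgebra $V^H$.

**The A-model algebra.** Place the inputs on the imaginary axis in $\mathbb C$ and the output at $\infty$, with all base points in the positive real direction. The form $dz$ defines framed $W$-structures $\sigma_0$, with group $\mathbb C^*$ and sectors $(J,\dots,J,J^{-1})$. When the frame at $\infty$ is normalized by the gluing element, these are compatible with gluing outputs to inputs.

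Twist $\sigma_0$ by the $\Gamma$-bundle with monodromies $\gamma_iJ^{-1}$ and trivial holonomy along the horizontal rays from the inputs to $+\infty$. With two inputs, $\Lambda$ on this structure defines a product on $\mathcal H$. It respects both decompositions in (2.1).

Both bracketings of a triple product compute the degree-zero part of $\Lambda$ on the connected family of three ordered inputs. So the product is associative. Interchanging two inputs moves one of them across the other's ray, and (A2) then gives (9.1), after passing to the opposite algebra if necessary.

By (A5), disjoint sums give tensor products. By (A6), the subalgebra $V^H$ is the FJRW ring. That ring is supercommutative, so passing to the opposite algebra does not affect it.

It therefore suffices to give an isomorphism of the two algebras, respecting (2.1), when $W$ is a single Fermat, chain or loop polynomial. On $V_1=A$ we use (M).

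**Module structure.** Apply Proposition 3.1(a) to $W\oplus W$ and the element $(h,h^{-1})$. By (6.1) and (A2), its operators $C_a(0)$ agree on eigenvectors with multiplication in $\mathcal H\otimes\mathcal H$, up to roots of unity.

So $V_h\otimes V_{h^{-1}}$ is a cyclic $A\otimes A$-module, killed by the eigenvectors that $(h,h^{-1})$ moves. Hence $V_h$ is cyclic and is killed by the $y_i$ that $h$ moves. By dimension, it is $\operatorname{Jac}(f^h)\xi_h$ in the A-model too.

**Products of twisted sectors.** If $h\ne1$ and $V_h\cap\mathcal H_\gamma\ne0$, then $\gamma$ fixes some variable. It therefore fixes the last variable $x_N$ of $W$. For two such sectors, $\gamma\gamma'J^{-1}$ moves $x_N$, so it fixes no variable, and its sector lies in $V_1$. Thus in both algebras $V_hV_{h'}=0$ whenever $h$, $h'$ and $hh'$ are all nontrivial.

It remains to compare $\xi_h\xi_{h^{-1}}$. In the A-model it is nonzero, since the pairing is perfect and both modules are cyclic. In both algebras it has degree $2\deg\xi_h$ and is killed by the kernel of $A\to\operatorname{Jac}(f^h)$.

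By Gorenstein duality in $A$, such elements form a line, dual to the socle of $\operatorname{Jac}(f^h)$. For each pair $\{h,h^{-1}\}$ we can therefore rescale the generators so that the two products agree. The products in the opposite order then agree by (9.1).

This identifies the two algebras. Taking tensor products and restricting to $V^H$ gives the required ring isomorphism. Both traces are supported on the socle of $A$, so they agree once the residue is normalized as in (M). ∎

## References

- [Ba] A. Basalaev, *Landau–Ginzburg mirror symmetry for ADE singularities*, arXiv:2609.33442.
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BD] A. Beilinson, V. Drinfeld, *Chiral Algebras*, AMS, 2004.
- [BT] A. Basalaev, A. Takahashi, *Hochschild cohomology and orbifold Jacobian algebras associated to invertible polynomials*, arXiv:1802.03912.
- [BTW] A. Basalaev, A. Takahashi, E. Werner, *Orbifold Jacobian algebras for invertible polynomials*, arXiv:1608.08962.
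- [CR] A. Chiodo, Y. Ruan, *Landau–Ginzburg/Calabi–Yau correspondence for quintic three-folds via symplectic transformations*, Invent. Math. 182 (2010).
- [De] P. Deligne, *Théorie de Hodge II, III*, Publ. Math. IHÉS 40 (1971) and 44 (1974).
- [FJJS] A. Francis, T. Jarvis, D. Johnson, R. Suggs, *Landau–Ginzburg mirror symmetry for orbifolded Frobenius algebras*, Proc. Sympos. Pure Math. 85 (2012).
- [FJR1] H. Fan, T. Jarvis, Y. Ruan, *The Witten equation, mirror symmetry, and quantum singularity theory*, Ann. of Math. 178 (2013).
- [FJR2] H. Fan, T. Jarvis, Y. Ruan, *The Witten equation and its virtual fundamental cycle*, arXiv:0712.4025.
- [FT] D. Freed, C. Teleman, *Topological dualities in the Ising model*, Geom. Topol. 26 (2022).
- [GR] S. Guo, D. Ross, *Genus-one mirror symmetry in the Landau–Ginzburg model*, Algebr. Geom. 6 (2019).
- [Gu] J. Guéré, *A Landau–Ginzburg mirror theorem without concavity*, Duke Math. J. 165 (2016).
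- [HLSW] W. He, S. Li, Y. Shen, R. Webb, *Landau–Ginzburg mirror symmetry conjecture*, arXiv:1503.01757.
- [HM] C. Hertling, Yu. Manin, *Unfoldings of meromorphic connections and a construction of Frobenius manifolds*, in *Frobenius Manifolds*, Vieweg, 2004.
- [HPSV] W. He, A. Polishchuk, Y. Shen, A. Vaintrob, *A Landau–Ginzburg mirror theorem via matrix factorizations*, arXiv:2001.00536.
- [JKK] T. Jarvis, R. Kaufmann, T. Kimura, *Pointed admissible G-covers and G-equivariant cohomological field theories*, Compos. Math. 141 (2005).
- [KL] Y.-H. Kiem, J. Li, *Quantum singularity theory via cosection localization*, arXiv:1806.00116.
- [Kr] M. Krawitz, *FJRW-rings and Landau–Ginzburg mirror symmetry*, arXiv:0906.0796.
- [Mi] T. Milanov, *Analyticity of the total ancestor potential in singularity theory*, Adv. Math. 255 (2014).
- [Sh] D. Shklyarov, *On Hochschild invariants of Landau–Ginzburg orbifolds*, arXiv:1708.06030.
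- [Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
- [Tu] J. Tu, *Categorical Saito theory, II: Landau–Ginzburg orbifolds*, arXiv:1910.00037.
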